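\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}

\title{Non-abelian Cohen--Lenstra moments at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
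Liu computed, as $q\to\infty$, the average number of unramified $H$-extensions with a given lifting invariant of a $\Gamma$-extension of $\F_q(t)$, assuming that $q$ is prime to $|\Gamma||H|$. We let the characteristic $p$ divide $|H|$, for every $\Gamma$ of order prime to $p$ and with no new congruence condition on $q$. Liu's formula holds unchanged whenever the Sylow $p$-subgroup of $H$ is normal, and in particular for all nilpotent $H$. For every $p$-solvable $H$, it holds separately for each ramification type outside a set of density zero. The proof determines components of tame Hurwitz spaces in characteristic dividing the order of the group, by controlling the $p$-rank of a generic cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a non-trivial finite group $\Gamma$. The heuristics of Cohen--Lenstra \cite{CL} and Cohen--Martinet \cite{CM} describe how class groups vary among $\Gamma$-extensions. Over $\F_q(t)$ the moments of these distributions count points of Hurwitz schemes, a fact exploited by Ellenberg, Venkatesh and Westerland \cite{EVW}. Liu, Wood and Zureick-Brown \cite{LWZB} replaced the class group by the Galois group of the maximal unramified extension, and computed its $H$-moments as $q\to\infty$. Liu \cite{Liu} then allowed roots of unity in the base field, by recording a lifting invariant $\omega$.

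These function field theorems assume that $|H|$ is prime to the characteristic $p$. The Hurwitz scheme is then finite \'etale over a configuration space, and its components are braid group orbits. When $p$ divides $|H|$, most covers of characteristic $0$ have bad reduction. The Hurwitz scheme in characteristic $p$ is no longer finite over the configuration space, and the braid group does not act on its fibres. In this paper we find its components by other means.

\subsection{Main results}

Let $q$ be a power of a prime $p\nmid|\Gamma|$. Let $E_\Gamma(q^n,\F_q(t))$ be the set of $\Gamma$-extensions $K/\F_q(t)$, each with an identification of its Galois group with $\Gamma$, that split completely at $\infty$ and have branch divisor of degree $n$. Let $G^\#(K)$ be the Galois group of the maximal unramified extension of $K$ that is split completely above $\infty$ and has degree prime to $|\Gamma|$. Unlike \cite{Liu}, we keep the extensions of degree divisible by $p$.

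A finite $\Gamma$-group $H$ is \emph{admissible} if $|H|$ is prime to $|\Gamma|$ and the elements $h^{-1}\gamma(h)$ generate $H$. To each $\pi\in\Sur_\Gamma(G^\#(K),H)$ we attach a homomorphism $\omega_\pi$ from $\hat\Z(1)$ to $H_2(H\rtimes\Gamma,\Z)_{(p|\Gamma|)'}$ (Definition~\ref{def:omega}). When $p\nmid|H|$ it is Liu's invariant $\pi_*\circ\omega_{K^\#/K}$.

\begin{theorem}\label{thm:main}
Let $H$ be a finite admissible $\Gamma$-group and $\delta:\hat\Z(1)\to H_2(H\rtimes\Gamma,\Z)_{(|\Gamma|)'}$ a homomorphism. Then
\[
\lim_{N\to\infty}\ \lim_{\substack{q\to\infty\\ (q,|\Gamma|)=1\\ \ord(\im\delta)\mid q-1}}
\frac{\sum\limits_{n\le N}\ \sum\limits_{K\in E_\Gamma(q^n,\F_q(t))}\#\{\pi\in\Sur_\Gamma(G^\#(K),H)\mid\omega_\pi=\delta\}}{\sum\limits_{n\le N}\#E_\Gamma(q^n,\F_q(t))}=\frac1{[H:H^\Gamma]},
\]
where $q$ runs over the powers of those primes $p$ for which $H$ has a normal (possibly trivial) Sylow $p$-subgroup. In particular, if $H$ is nilpotent, then $q$ may be any prime power satisfying the two displayed conditions.
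\end{theorem}

The inner limit may be read as either a $\limsup$ or a $\liminf$. The case of a trivial Sylow subgroup is \cite[Thm.~1.1]{Liu}. At the other extreme, if $H$ is a $p$-group, then $\omega_\pi$ is trivial and we obtain every moment of the $p$-class tower group in characteristic $p$. For an abelian $p$-group the moment is $1/|H|$, the value predicted by Cohen and Martinet at the other primes.

For more general $H$ we separate the fields by their ramification. Fix $p$ and a generator of $\hat\Z(1)_{(p)'}$. The \emph{type} of $K$ is the vector $m=(m_\kappa)$, indexed by the non-trivial conjugacy classes $\kappa$ of $\Gamma$, in which $m_\kappa$ counts the geometric branch points with inertia generator in $\kappa$. Write $E_\Gamma(m,q)$ for the set of fields of type $m$, and put
\[
|m|=\sum_\kappa m_\kappa,\qquad \one=(1,\dots,1),\qquad \Lambda_\varepsilon=\{m\mid m_\kappa\ge\varepsilon|m|\text{ for all }\kappa\}.
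\]
A set $\Sigma$ of types is \emph{sparse} if, for each $\varepsilon>0$, the size of $\Sigma\cap\Lambda_\varepsilon\cap(m+\Z\one)$ is bounded independently of $m$. Such a set has density zero, when types are ordered by $|m|$, in every lattice containing $\one$. This applies to the lattice of types fixed by the Frobenius of $\F_q$.

\begin{theorem}\label{thm:types}
Let $p\nmid|\Gamma|$, and let $H$ be a finite $p$-solvable admissible $\Gamma$-group. There is a sparse set $\Sigma$ such that, for every type $m\notin\Sigma$ and every $\delta$,
\[
\lim_{q\to\infty}\frac1{\#E_\Gamma(m,q)}\sum_{K\in E_\Gamma(m,q)}\#\{\pi\in\Sur_\Gamma(G^\#(K),H)\mid\omega_\pi=\delta\}=\frac1{[H:H^\Gamma]}.
\]
Here $q$ runs over the powers of $p$ with $\ord(\im\delta)\mid q-1$ and $E_\Gamma(m,q)\ne\emptyset$. If $H$ has $p$-length at most $1$, then $\Sigma\cap\Lambda_\varepsilon$ is finite for every $\varepsilon>0$.
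\end{theorem}

When $|\Gamma|$ is even, the Feit--Thompson theorem shows that Theorem~\ref{thm:types} applies to every admissible $H$.

The main difficulty comes from the types in which a class and its inverse occur with very different multiplicities. These are almost all types, unless every element of $\Gamma$ is conjugate to its inverse. Such covers need not be generically ordinary, and their $p$-rank can drop when they degenerate. An \'etale $p$-cover of the generic curve may then be invisible at the boundary. Two results, which may be of independent interest, deal with this. Theorem~\ref{thm:prank} shows that the generic $p$-rank is within a constant of the bound imposed by the group action. Theorem~\ref{thm:nojump} shows, for groups of order prime to $p$, that no $p$-rank is lost when two inverse branch points collide.

\subsection{Prior works and further questions}

For $p\nmid|H|$, Landesman and Levy \cite{LL} proved Liu's formula for each fixed $q$ that is large in terms of $H$ and $\Gamma$. Sawin and Wood \cite{SW} refined it using the Artin--Verdier fundamental class. Both works assume $(q,|\Gamma||H|)=1$, so neither covers the new cases above.

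At the characteristic, Cais, Ellenberg and Zureick-Brown \cite{CEZB} gave heuristics for the $p$-torsion of Jacobians. For hyperelliptic curves, large-$q$ results on class groups follow from $p$-adic monodromy; see \cite{Achter}. The bound on the $p$-rank mentioned above goes back to Bouw \cite{Bouw}, and Blache \cite{Blache} proved generic $\mu$-ordinarity for abelian covers of $\PP^1$ of order prime to $p$. Theorem~\ref{thm:prank} is less precise, but allows every finite group.

Several of our tools are borrowed. Splitting off and conjugating blocks of branch points is the method of Conway and Parker \cite{FV,Wood}. The first half of the proof of Theorem~\ref{thm:prank} is modelled on Grauert--M\"ulich arguments, in particular on their use in isomonodromy by Landesman and Litt \cite{LaLi}. Lemma~\ref{lem:helly} rests on D.~E.~Cohen's Noetherianity theorem \cite{HS}. The passage from components to moments follows \cite{LWZB,Liu}.

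One would like to delete the condition $(q,|H|)=1$ for every admissible $H$, and we fall short of this in two ways. We do not treat groups that are not $p$-solvable. For $p$-solvable groups without a normal Sylow $p$-subgroup, we do not bound the contribution of the types in $\Sigma$. We also prove nothing for fixed $q$.

\subsection{Outline of the paper}

Section~\ref{s:setup} sets up the gluing of components, the invariant, and Artin--Schreier theory. Section~\ref{s:prank} proves the two results on $p$-ranks. In Section~\ref{s:comp}, we treat extensions by $p$-groups in \S\ref{ss:p} and by groups of order prime to $p$ in \S\ref{ss:pprime}. We then classify the components of almost every type in \S\ref{ss:class}, and bound the number of components of every type in \S\ref{ss:bound}. Section~\ref{s:moments} deduces the main theorems.

\subsection{Notation}

We write $k=\overline{\F}_p$. The fixed generator of $\hat\Z(1)_{(p)'}$ gives each tame inertia group a generator. A $p'$-group is a group of order prime to $p$, and the subscript $(n)'$ denotes the prime-to-$n$ part. If $g$ is an operator of order prime to $p$ on a $k$-vector space, we record its eigenvalues by their \emph{exponents}, which are rational numbers in $[0,1)$. Constants may always depend on the groups and on $p$.

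\section{Hurwitz spaces and the invariant}\label{s:setup}

Let $G$ be a finite group. Let $c$ be a generating set of non-trivial elements of order prime to $p$, closed under conjugation and inversion. When $G=H\rtimes\Gamma$ with $H$ admissible, we always take $c$ to be the set of conjugates of the elements of $\Gamma\setminus\{1\}$. Its classes then correspond to the non-trivial classes of $\Gamma$.

\subsection{Revisit: admissible covers and gluing}\label{ss:glue}

A \emph{cover} is a tame $G$-Galois cover $Y\to\PP^1$ over an algebraically closed extension of $k$, with a marked point above $\infty$, whose inertia generators over $\mathbb A^1$ lie in $c$. The curve $Y$ may be disconnected. The \emph{degree} is the number of branch points in $\mathbb A^1$. The \emph{boundary} is the inverse of the inertia generator at the marked point. The \emph{group} of the cover is the stabilizer of the component through the marked point.

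Covers of given degree and boundary form a scheme of finite type, \'etale over the configuration space of $\mathbb A^1$ \cite{RW}. Let $\cM_h=\cM_h(G)$ be the set of components over $k$, in all degrees, with boundary $h$. A component is \emph{full} if its group is $G$. Moving the marked point by $g\in G$ gives a map $u\mapsto{}^gu$ from $\cM_h$ to $\cM_{ghg^{-1}}$. We use three standard facts.

\begin{enumerate}
\item[(F1)] A tame admissible cover of a pointed tree of projective lines has the same deformations as the tree, up to extracting roots of the smoothing parameters at the ramified nodes \cite{Wewers,RW}. It therefore determines an element of $\cM_h$, which is constant in connected families.

\item[(F2)] For a $p'$-group, the stacks of admissible covers, with or without chosen points above the branch points, are smooth and proper over the Witt vectors of $k$ \cite{ACV,RW}. So their components and gluing maps are those of characteristic $0$, where components are braid orbits of tuples. There the Conway--Parker theorem holds \cite[Thm.~3.1]{Wood}: for tuples that generate $G$ and contain enough entries from each class, the product $[g_1]\cdots[g_n]$ gives a bijection from the braid orbits of a given type to the elements of that type in the group
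\[
U(G,c)=\langle[g],\ g\in c\mid[g][g'][g]^{-1}=[gg'g^{-1}]\rangle .
\]

\item[(F3)] Let $M$ be a normal $p'$-subgroup of $G$. A $G$-cover is an $M$-cover of its $G/M$-quotient with descent data, so the theory of specialization of prime-to-$p$ covers applies to it \cite[XIII]{SGA1}, \cite{Wewers}. Thus it degenerates admissibly whenever its quotient does. Moreover, fix a $G/M$-cover and lift it to the Witt vectors. The admissible $G$-covers above it, with some additional moving branch points whose inertia lies in $M$, form a smooth proper stack. Its components can be computed in characteristic $0$.
\end{enumerate}

Suppose that $h,h'$ generate a $p'$-group. For $u\in\cM_h$ and $v\in\cM_{h'}$, define $uv\in\cM_{hh'}$ by attaching members of $u$ and $v$ to the three-point cover with branch cycles $(h,h',(hh')^{-1})$. Apply (F2) to three-point and four-point covers, and then (F1). We find that $\coprod_{h\in S}\cM_h$ is a monoid for each $p'$-subgroup $S$, and that
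\[
uv={}^hv\cdot u\quad(u\in\cM_h),\qquad {}^g(uv)={}^gu\,{}^gv.
\]
In particular $\cM_1$ is central. The group of $uv$ is generated by the groups of $u$ and $v$. If $v\in\cM_1$, then $uv$ is also obtained by attaching $v$ at an unramified point of the marked component of a member of $u$. Moving that point shows that
\begin{equation}\label{eq:conj}
u\cdot{}^gv=uv\qquad\text{if $u$ is full, $v\in\cM_1$ and $g\in G$.}
\end{equation}

Let $[g]\in\cM_g$ be the component of degree one. We call $\varpi_g=[g][g^{-1}]$ a \emph{pair} and $\beta_g=[g]^{\ord(g)}$ a \emph{block}. Both lie in $\cM_1$, and $\beta_g\beta_{g^{-1}}=\varpi_g^{\ord(g)}$. If $G=H\rtimes\Gamma$, let $\varpi$ be the product of the $\varpi_\gamma$ over representatives $\gamma\in\Gamma$ of the classes $\kappa$. Its type is $2\cdot\one$.

\begin{lemma}\label{lem:blocks}
A component whose group is a $p'$-group is the product of some blocks and a component of bounded degree with the same group.
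\end{lemma}

\begin{proof}
By (F2) we may use tuples. In a long tuple, some $g$ occurs more than $\ord(g)$ times. Move $\ord(g)$ of these entries to the end. This conjugates the other entries by powers of $g$, and one copy of $g$ remains among them, so they generate the same group. Now repeat.
\end{proof}

\subsection{Definition of the invariant}

Let $G=H\rtimes\Gamma$ with $H$ admissible, and put $B=H_2(G,\Z)_{(p|\Gamma|)'}$. Since $G^{\mathrm{ab}}=\Gamma^{\mathrm{ab}}$, there is a unique $(p|\Gamma|)'$-Schur covering
\[
1\longrightarrow B\longrightarrow\widehat G=\widehat H\rtimes\Gamma\longrightarrow G\longrightarrow1 .
\]
The group $\widehat H$ is admissible and $H_2(\widehat G,\Z)_{(p|\Gamma|)'}=0$. Every element of $c$ has a unique lift of the same order. By (F3), each $G$-cover with boundary $1$ therefore lifts uniquely to a $\widehat G$-cover of the same degree, with boundary in $B$.

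\begin{definition}\label{def:omega}
For $x\in\cM_1(G)$, let $\omega(x)\in B$ be the boundary of its lift. If $x$ contains the $G$-cover defined by $\pi\in\Sur_\Gamma(G^\#(K),H)$, let $\omega_\pi$ send the fixed generator of $\hat\Z(1)_{(p)'}$ to $\omega(x)$.
\end{definition}

The homomorphism $\omega_\pi$ is the inverse of the tame monodromy of the lift at $\infty$, so it does not depend on the generator. For $p\nmid|H|$ it agrees with Liu's invariant by \cite[Cor.~2.15]{Liu}. The map $\omega$ is multiplicative and compatible with quotients of $H$. It is trivial on pairs and on covers induced from $\Gamma\subset G$.

\subsection{Artin--Schreier theory}\label{ss:AS}

We return to a general $(G,c)$. Let $A$ be a finite $\F_p[G]$-module and $Y\to X$ an admissible cover with boundary $1$. Put
\[
\cE=(\cO_Y\otimes A)^G(-\infty),\qquad V=V_A=H^1(X,\cE)^{F=1},\qquad W=H^1(X,\cE)^\vee,
\]
where $F$ is the $p$-th power map on $\cO_Y$. Since $H^0(\cE)=0$, the space $H^1(\cE)$ forms a vector bundle in families. By Serre duality, $W$ consists of the $G$-invariant $A^\vee$-valued sections of the dualizing sheaf of $Y$, with simple poles allowed above $\infty$. The adjoint of $F$ is the Cartier operator $\cC$.

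The forms with $\cC\eta=\eta$ are called \emph{logarithmic}. They make up the $\F_p$-dual of $V$, and $W$ is the direct sum of their span and the space $\cN$ on which $\cC$ is nilpotent. For $x\in\cM_1$, let $d_A(x)$ be $\dim\cN$ for a generic member of $x$.

Let $\widetilde G$ be an extension of $G$ by $A$. Locally on $X$, lifts of $Y$ to a marked $\widetilde G$-cover \'etale over $Y$ exist and are isomorphic, because the stabilizers in $G$ are $p'$-groups. Their sheaf of automorphisms is the kernel of $F-1$ on $\cE$. By the Artin--Schreier sequence, this sheaf has $H^1=V$ and $H^2=0$. Hence the set $\cL$ of lifts is a non-empty torsor under $V$.

In families, $V$ and $\cL$ are \'etale and separated over the base. So the lifts of a special fibre inject into those of the generic fibre. The injection is bijective exactly when $\dim\cN$ is the same on both. The components above $x$ are the orbits on $\cL$ of the absolute Galois group of the function field of $x$. We call this action the \emph{monodromy}.

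We will use explicit deformations. Take a smooth cover $Y$ over $K$, an element $g\in c$ of order $d$, and an unramified point of $Y$, lying over $t=0$, say. Let $R$ be a complete local $K$-algebra. Let $\varphi,\psi\in R[t]$ be monic of the same positive degree, and congruent to a power of $t$ modulo the maximal ideal. The $R[[t]]$-algebra with basis
\begin{equation}\label{eq:local}
1,\qquad\varphi^\alpha\psi^{1-\alpha}\quad(\alpha=1/d,\dots,(d-1)/d)
\end{equation}
is a $\langle g\rangle$-cover of the disc. Expanding $(\varphi/\psi)^{1/d}$ in powers of $1/t$ trivializes it on the formal punctured disc. Patching it to $Y$ gives a finite flat $G$-cover of $\PP^1_R$.

For $\varphi=\psi=t$, we say that $Y$ carries a \emph{collapsed pair}. This curve is obtained by attaching $\varpi_g$ to $Y$ and contracting the new rational components, and the contraction changes none of $W$, $V$, $\cL$. The forms in $W$ acquire simple poles at the collapsed pair, so $\cN$ is the same as for $Y$. Hence
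\begin{equation}\label{eq:mono}
d_A(x\varpi_g)\le d_A(x).
\end{equation}
The kernel of the restriction from $V$ to the space $V$ of $Y$ is isomorphic to $A/A^g$. We call it the \emph{toric subspace} of the collapsed pair. A logarithmic form is orthogonal to it exactly when the form has no residue there.

\section{The $p$-rank of a generic cover}\label{s:prank}

Let $A$ be irreducible. Then $A\otimes k$ is a sum of absolutely irreducible modules $A_1,\dots,A_f$, all of one dimension $r$, which Frobenius permutes cyclically. We decompose $\cE$, $W$ and $\cN$ accordingly. For every $j$,
\[
\dim_{\F_p}V=f\,(a_j-\dim\cN_j),\qquad\text{where }a_j=\dim W_j .
\]
By Riemann--Roch, $a_j$ is a sum of exponents of the inertia generators on $A_j$. So it is linear in the numbers of branch points in each class. Multiplying by a pair adds the same amount to every $a_j$.

\subsection{The upper bound is attained up to a constant}

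\begin{theorem}\label{thm:prank}
For each $\varepsilon>0$ there is a constant $C$ with the following property. Let $x\in\cM_1$ be full of degree $n$, and suppose that the classes occurring at least $\varepsilon n$ times generate $G$. Then $\min_j\dim\cN_j\le C$ for a generic member of $x$. Consequently
\[
f\min_ja_j-fC\le\dim_{\F_p}V\le f\min_ja_j .
\]
\end{theorem}

\begin{proof}
We may assume that $n$ is large. The generic cover $Y$ has independent branch points $x_1,\dots,x_n$ and is defined over $K=k(x_1,\dots,x_n)^{\mathrm{sep}}$. Its function field $L$ is separable over $k(t,x_1,\dots,x_n)$. So the Hasse derivatives $\partial_t^{(l)}$ and $\partial_i^{(l)}$ in these variables extend to $L$, where they commute with each other and with $G$.

A form $u\,dt$ is killed by $\cC^\lambda$ exactly when $\partial_t^{(p^\lambda-1)}u=0$. Thus $\cN$ is defined over $K$, and the $\partial_i^{(l)}$ preserve $\ker\cC^\lambda$. Measure orders above $x_i$ in powers of $t-x_i$. Then $\partial_i^{(l)}$ lowers the order of $u$ above $x_i$ by at most $l$, and it preserves the lower bounds on the order above the other branch points and $\infty$. It creates no poles elsewhere.

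\emph{Step 1: if $\dim\cN_j$ is large, then $\cN_j$ spans $L\otimes A_j^\vee$ over $L$.}
Fix a power $Q$ of $p$ with $Q>4r|G|^2/\varepsilon$. For an effective divisor $\Delta$ supported on the $x_i$, let $\Phi(\Delta)$ be the $L$-span of the space $\cN_j(-Q\Delta)$ of forms with additional vanishing along $Q\Delta$. Start with $\Delta=0$, and add a point whenever this makes $\Phi(\Delta)$ smaller. We reach a $\Delta$ of degree at most $r$ such that
\[
\Phi:=\Phi(\Delta)=\Phi(\Delta+x_i)\quad\text{for all }i.
\]
If $\dim\cN_j>Qr^2$, then $\Phi\ne0$.

For $l<Q$, the operator $\partial_i^{(l)}$ maps $\cN_j(-Q\Delta-Qx_i)$ into $\cN_j(-Q\Delta)$. By the Leibniz rule it preserves $\Phi$. Translating $t$ and all the $x_i$ simultaneously preserves $\cN_j(-Q\Delta)$, so the $\partial_t^{(l)}$ with $l<Q$ preserve $\Phi$ too. All these derivatives with $l>0$ therefore kill the entries of the reduced echelon basis of $\Phi$. So each entry is $z^Q$ for some $z\in L$.

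The entries are ratios of minors of matrices of forms. They have degree at most $r|G|n$ as functions on $Y$, so $z$ has degree at most $r|G|n/Q$. By Riemann's inequality, $K(t,z)$ has genus at most $r|G|^2n/Q<\varepsilon n/4$. On the other hand, our hypothesis shows that any intermediate field of $L/K(t)$ other than $K(t)$ is ramified over at least $\varepsilon n$ points. Its genus is then at least $\varepsilon n/2-|G|$. Hence $z\in K(t)$.

Thus $\Phi$ is defined over $K(t)$. It is spanned by $G$-invariant vectors, so it descends to a non-zero $G$-stable subspace of $K(t)\otimes A_j^\vee$. By absolute irreducibility, this is the whole space.

\emph{Step 2: $\cN$ does not span $L\otimes A^\vee$.}
Suppose that it does, and let $\lambda\ge1$ be minimal with $\cC^\lambda\cN=0$. For $b\in k$ put $\xi(t)=1/(t-b)$. For $u\,dt\in\cN$, consider the Lie derivative
\[
\theta=\Bigl(\partial_t(\xi u)+\sum_i\xi(x_i)\,\partial_iu\Bigr)dt .
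\]
It is killed by $\cC^\lambda$. The vector field $\xi\partial_t+\sum\xi(x_i)\partial_i$ is tangent to each divisor $t=x_i$. So $\theta$ satisfies the conditions defining $W$, except above $b$, where its principal part is $-u(b)\,dt/(t-b)^2$. For all but finitely many $b$, the values $u(b)$ span the fibre.

Work now over $\overline K$. By duality there is $v\in H^1(\cE)$ with $F^\lambda v=0$ and $F^{\lambda-1}v\ne0$. Represent $v$ by a finitely supported adele $(v_P)$. There is a rational section $w$ of $\cE$ such that $F^\lambda v_P-w$ is regular at $P$ for every $P$. Let $b$ lie outside the support. Since $\cC^\lambda\theta=0$, each $\langle F^\lambda v_P,\theta\rangle$ has residue zero at $P$. So $\langle w,\theta\rangle$ has no residue away from $b$, and hence none at $b$. This says that $\langle\partial_tw,u\rangle$ vanishes at $b$.

It follows that $dw=0$, so $w=Fw_1$ for a rational section $w_1$. Then $F^{\lambda-1}v_P-w_1$ is regular at $P$ for every $P$. Thus $F^{\lambda-1}v=0$, a contradiction.

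The two steps show that $\dim\cN_j\le Qr^2$ for some $j$.
\end{proof}

\subsection{Collapsing a pair loses no $p$-rank}

By Theorem~\ref{thm:prank}, the inequality \eqref{eq:mono} is rarely strict. That alone would allow it to be strict for all types in certain degrees. The next theorem excludes this.

\begin{theorem}\label{thm:nojump}
Let $G=H\rtimes\Gamma$ be a $p'$-group and let $\varepsilon>0$. If $x\in\cM_1$ is full, with type in $\Lambda_\varepsilon$ and sufficiently large degree, then $d_A(x\varpi_g)=d_A(x)$ for every $g\in c$.
\end{theorem}

We first prove a statement of Helly type. Let $\cB$ be a vector bundle on $\PP^1_K$, where $K\supset k$, and let $T_1,\dots,T_J\in K$ be distinct. At each $T_a$, suppose given a gluing matrix $\theta_a$ over $K[s_a]/(s_a^b)$ that is congruent to $1$ modulo $s_a$. For $S\subset\{1,\dots,J\}$, regluing at the $T_a$ with $a\in S$ gives a bundle $\cB_S$ over the ring $K[s_a:a\in S]/(s_a^b:a\in S)$.

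\begin{lemma}\label{lem:helly}
There is a number $J_0$ such that, if $H^1(\cB_S)$ is free whenever $|S|\le J_0$, then it is free for every $S$. The number $J_0$ depends only on $b$, on the rank of $\cB$, and on bounds for $h^0(\cB)$, $h^1(\cB)$ and the pole orders of the $\theta_a$.
\end{lemma}

\begin{proof}
There are finitely many possible splitting types, so fix one. We may normalize $\theta_a-1$ to be a principal part. Then $T_a$ and $\theta_a$ are given by a bounded number of coordinates $X_{1,a},\dots,X_{e,a}$.

Freeness of $H^1(\cB_S)$ is the vanishing of a Fitting ideal. Expand its generators in the $s_a$ and clear the denominators $T_a-T_{a'}$. This gives a finite set $I_S$ of universal polynomials in the $X_{i,a}$ with $a\in S$. We may choose these sets compatibly with permutations, for all finite $S\subset\mathbb N$.

Cohen's theorem \cite{HS} says that an ideal of $k[X_{i,a}:i\le e,\ a\in\mathbb N]$ stable under permutations of $\mathbb N$ is generated by finitely many orbits. So, for some $J_0$, every $I_S$ lies in the ideal generated by those with $|S|\le J_0$. Extend the given data to all $a\in\mathbb N$ by taking $\theta_a=1$ at further distinct points. The generators vanish on these data, and hence so does every $I_S$.
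\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nojump}]
Let $n$ be the degree of $x$, and choose $j$ with $a_j$ minimal. For a component $y$ write $\nu(y)=\dim\cN_j$. The components below differ from $x$ by boundedly many pairs. So they have the same minimal index $j$, and Theorem~\ref{thm:prank} for $\varepsilon/2$ gives $\nu\le C$, where we take $C$ to be a positive integer. We must prove $\nu(x\varpi_g)=\nu(x)$.

Put $\lambda=fC$, and let $\cB$ be the cokernel of $F^\lambda$ on $\cE_j$. This is a vector bundle of rank $r(p^\lambda-1)$ on the $\lambda$-th Frobenius twist of $\PP^1$. Its cohomology groups are the kernel and cokernel of $F^\lambda$ on $H^1(\cE_j)$. Both have dimension $\nu$.

Suppose that $\nu(x\varpi_g)<\nu(x)$. Let $J$ be an integer, to be fixed independently of $n$. By Lemma~\ref{lem:blocks} and \eqref{eq:conj}, for large $n$ we have $x=x_0\varpi_g^{CJ}$ with $x_0$ full. The sequence $\nu(x_0\varpi_g^i)$ decreases at most $C$ times. So there is a full $y=x_0\varpi_g^i$ with
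\begin{equation}\label{eq:jump}
\nu:=\nu(y)=\dots=\nu(y\varpi_g^{J-1})>\nu(y\varpi_g^J).
\end{equation}
On a generic member of $y$, apply \eqref{eq:local} at $J$ independent generic points $P_a$, with $\varphi=t-P_a$ and $\psi=t-P_a-s_a$. Put $\rho=a_j(y\varpi_g^J)-\nu+1$. Let $\sigma$ be the $\rho$-th exterior power of $F^\lambda$ on $H^1(\cE_j)$. By \eqref{eq:jump}, $\sigma\ne0$.

\smallskip
\emph{Claim. There is a constant $b$, independent of $J$, such that $\sigma\not\equiv0$ modulo $(s_1^b,\dots,s_J^b)$ when $n$ is large in terms of $J$.}
\smallskip

Grant this. Modulo $s_a^b$, the lattice \eqref{eq:local} differs from that of the collapsed pair by poles of order bounded in terms of $b$. So Lemma~\ref{lem:helly} applies to $\cB$. Take $J=J_0+1$. By \eqref{eq:jump}, $H^1(\cB_S)$ is free of rank $\nu$ when $|S|<J$. By the lemma, it is also free when $|S|=J$. This says that $\sigma\equiv0$, contrary to the claim.

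To prove the claim, take the closure of $y\varpi_g^J$ in the stack of admissible covers, with the branch points labelled in all possible ways. It is smooth and proper by (F2), and $\sigma$ is a section of
\[
\mathcal V=\textstyle\bigwedge^\rho F^{\lambda*}W_j\otimes\bigwedge^\rho W_j^\vee .
\]
Let $D_a$ be the normalized closed stratum on which $a$ pairs have collapsed and the remaining cover lies in $y\varpi_g^{J-a}$. That cover is connected, so $D_a$ is irreducible up to relabelling. Put $\sigma_0=\sigma$. Inductively, let $b_{a+1}$ be the order of $\sigma_a$ along $D_{a+1}$, and let $\sigma_{a+1}$ be its leading coefficient there. Thus $\sigma_a$ is a section over $D_a$ of $\mathcal V$, twisted by the powers $-b_1,\dots,-b_a$ of the normal bundles. The monomial $s_1^{b_1}\cdots s_J^{b_J}$ occurs in $\sigma$, so it suffices to bound the $b_a$.

On $D_a$, let one branch point $x_1$ move over $\PP^1$, and fix all other special points in generic position. This gives a proper curve, of some degree $\Delta$ over the $x_1$-line. We divide all degrees and intersection numbers on it by $\Delta$, so we may pass to finite covers. The normal bundles then have degree $O(1)$.

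We next bound the line subbundles of $\mathcal V$. For a form $\eta$ and a fixed generic $t_0$, the values of $(t_0-x_1)\eta/dt$ above $t_0$ are regular for finite $x_1$ and have at most a simple pole at $x_1=\infty$. Evaluation at enough points $t_0$ therefore embeds $W$, for any module, in a sum of line bundles of degree $1$. For the regular representation, $W$ has the degree of the Hodge bundle, which is non-negative. It has rank $O(n)$, and $W_j$ is a direct summand of it because $p\nmid|G|$. Hence $\deg W_j\ge-O(n)$. Since
\[
\textstyle\bigwedge^\rho W_j^\vee=\bigwedge^{\nu-1}W_j\otimes(\det W_j)^{-1},
\]
the bundle $\mathcal V$ embeds in a sum of line bundles of degree $O(n)$. So the zeros of $\sigma_a$ on the curve have total multiplicity $O(n+b_1+\dots+b_a)$.

Finally, we show that the curve meets $D_{a+1}$ in $\gg n$ points. By (F2), its sheets are described by the braid orbit of $y\varpi_g^{J-a}$. When $x_1$ meets another branch point, $D_{a+1}$ is reached on the sheets $(g,g^{-1},\mathbf g)$ with $\mathbf g$ in the braid orbit of $y\varpi_g^{J-a-1}$. Let $m'$ be the type of the latter orbit, and let $M_0$ be a large constant. By the Conway--Parker theorem, every tuple of type $m'-M_0\one$ extends to a tuple in this orbit. All multiplicities are at least $\varepsilon n/2$, so there are as many such tuples, up to a constant factor, as tuples of the type of $y\varpi_g^{J-a}$. Hence a fixed positive proportion of the sheets reach $D_{a+1}$ at each collision.

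We conclude that $b_{a+1}n\ll n+b_1+\dots+b_a$, with a constant independent of $J$. The claim follows by induction on $a$.
\end{proof}

\section{Components of Hurwitz spaces in characteristic $p$}\label{s:comp}

\subsection{Extensions by a $p$-group}\label{ss:p}

Let $\widetilde G$ be an extension of $G$ by an irreducible $\F_p[G]$-module $A$. We allow as inertia generators the lifts of elements of $c$ that have order prime to $p$. If $G$ acts trivially on $A$, then $V=0$ and every cover has exactly one lift. The other case is as follows.

\begin{proposition}\label{prop:p}
Let $g\in c$ act non-trivially on $A$, and let $x\in\cM_1(G)$ be full with $d_A(x\varpi_g^2)=d_A(x)$. Then exactly one full component of $\cM_1(\widetilde G)$ lies above $x\varpi_g^2$.
\end{proposition}

\begin{proof}
Let $Y$ be a generic member of $x$. Choose a point of $Y$ that is generic over a field of definition of $Y$, and let $K$ be an algebraically closed field over which both are defined. Apply \eqref{eq:local} at this point, with
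\[
R=K[[y_1,y_2,z_1,z_2]],\qquad\varphi=(t-y_1)(t-y_2),\qquad\psi=(t-z_1)(t-z_2).
\]
The geometric generic fibre is a generic member of $x\varpi_g^2$. The symbols $V$ and $\cL$ refer to it.

The coordinates of a logarithmic form are integral over $R$, because their $p$-th powers are $R$-linear in them. So all these forms are defined over a finite normal local extension $R'$ of $R$, with maximal ideal $\mathfrak m$.

At each height one prime of $R'$ above an ideal $(y_i-z_j)$, a pair collapses. By hypothesis and \eqref{eq:mono}, $\dim\cN$ does not increase there, nor at the primes where two pairs collapse at distinct points. So $V$ and $\cL$ specialize bijectively, and each of these height one primes gives a toric subspace $T\subset V$.

\emph{Step 1: the subspaces $T$ span $V$.}
Otherwise there is a logarithmic form $\eta\ne0$ with no residue at any of these primes. Its specialization to $y_1=z_1$, $y_2=z_2$ is non-zero and has no residues at the two collapsed pairs. So it is one of the finitely many logarithmic forms $\eta_0$ on $Y$.

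The form $\eta_0$ does not take all its values in the fixed space of $g$. Indeed, it would then take them in the fixed space of all conjugates of $g$, which is zero. Since $Y$ is connected and our point is generic, each non-zero $g$-eigencomponent of $\eta_0$ is non-zero at that point.

Let $d=\ord(g)$ and $Q=p^\lambda\equiv1\pmod d$. Use a basis of eigenvectors of $g$ defined over $\F_Q$. A coordinate of $\eta$ on a non-trivial eigenspace has the form
\[
\eta'=h(t)\,\varphi^{-\alpha}\psi^{\alpha-1}\,dt,\qquad h\in R'[[t]],\quad\alpha=a/d\in(0,1).
\]
If the same coordinate of $\eta_0$ is non-zero, then $h$ is congruent modulo $\mathfrak m$ to $t^2$ times a unit. Among these coordinates choose one with $\min(\alpha,1-\alpha)$ smallest. After exchanging $\varphi$ and $\psi$ if necessary, $\alpha\le1/2$. Then $p\nmid a$, since otherwise applying $\cC$ would give such a coordinate with exponent $\alpha/p$.

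Put $e=\alpha(Q-1)$. The equation $\cC^\lambda\eta'=\eta'$ says that, for $\xi\in\mathfrak m$,
\begin{equation}\label{eq:cartier}
h(\xi)^Q=\text{the coefficient of $(t-\xi)^{Q-1}$ in }h\,\varphi^e\psi^{Q-1-e}.
\end{equation}
Modulo $y_i-z_j$, this gives $h(y_i)^Q\equiv w\,h(y_i)$, where $w$ is a unit at each height one prime above $(y_i-z_j)$. The residue at such a prime vanishes, so $h(y_i)$ lies in it. Therefore $y_i-z_j$ divides $h(y_i)$ locally, and it also divides $h(z_j)$. By normality,
\[
u_i=h(y_i)/\psi(y_i)\in R',\qquad v_j=h(z_j)/\varphi(z_j)\in R' .
\]
Now reduce \eqref{eq:cartier} modulo a prime above $(z_1-z_2)$. If $\alpha<1/2$, we get $v_j\equiv0$. If $\alpha=1/2$, we get $v_j\equiv v_j^Q\varphi(z_j)^e$. In both cases $v_j\in\mathfrak m$.

Weierstrass division and interpolation give
\[
h=\bigl(u_1+u'(t-y_1)\bigr)\psi+\bigl(v_1+v'(t-z_1)\bigr)\varphi+\varphi\psi h_1,
\qquad u'=\frac{u_2-u_1}{y_2-y_1},\quad v'=\frac{v_2-v_1}{z_2-z_1},
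\]
where $h_1\in R'[[t]]$ and $u'+v'\in R'$. Extend the order of vanishing at the closed point of $R$ to a discrete valuation $\mathrm{val}$ on $R'$, and give $t$ weight $1$. We have $\mathrm{val}(v')>-1$, hence $\mathrm{val}(u')>-1$. So $h$ equals $u_1\psi$ plus terms of weight greater than $2$. The coefficient of $t^2$ shows that $u_1$ is a unit.

Expand $\eta'$ as a Laurent series on the punctured disc, and let $\varrho$ be the coefficient of $dt/t$. The term of lowest weight in $\eta'$ is $u_1(\psi/\varphi)^\alpha dt$. Therefore
\[
\varrho=u_1\alpha\,(y_1+y_2-z_1-z_2)+(\text{terms with }\mathrm{val}>1).
\]
Since $p\nmid a$, we get $\mathrm{val}(\varrho)=1$. But $\cC^\lambda\eta'=\eta'$ gives $\varrho^Q=\varrho$. This contradiction proves Step 1.

\emph{Step 2: the monodromy is transitive on connected lifts.}
The set $\cL_0$ of disconnected lifts corresponds to the splittings of $\widetilde G\to G$. It is empty or a coset of the subspace $V_0=Z^1(G,A)$ of $V$.

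A coset of $T$ in $\cL$ consists of the lifts of the degenerate cover with a given restriction to its main part. They differ in the lift of $g$ used on the collapsed pair. If the restriction is disconnected, then one of these lifts is disconnected. If it is connected, they all lie in one component by \eqref{eq:conj}. So each coset of $T$ that avoids $\cL_0$ lies in one orbit. If $\cL_0$ is empty, Step 1 finishes the proof.

Otherwise identify $(\cL,\cL_0)$ with $(V,V_0)$. Collapsing the second pair gives, for each $T$, a toric subspace $T'$ such that the sum $V_0+T+T'$ is direct. In particular $V\ne V_0$. Fix $0\ne e'\in T'$. Suppose that $v,v'\notin V_0$ differ by an element of $T$. Either $v+T$ avoids $V_0$, or each step of
\[
v,\quad v+e',\quad v'+e',\quad v'
\]
lies in a coset avoiding $V_0$. So $v$ and $v'$ are in the same orbit.

By Step 1, any two points outside $V_0$ are joined by a path whose steps are non-zero elements of toric subspaces. It remains to reroute the path around $V_0$. No two consecutive vertices lie in $V_0$. Let $v_0+e_1,\ v_0,\ v_0+e_2$ be consecutive, with $v_0\in V_0$ and $e_1\in T$. If $e_1+e_2\notin V_0$, replace $v_0$ by $v_0+e_1+e_2$. Otherwise replace it by the three vertices $v_0+e_1+e'$, $v_0+e'$, $v_0+e_2+e'$.
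\end{proof}

\subsection{Extensions by a group of order prime to $p$}\label{ss:pprime}

In this subsection and the next, $G=H\rtimes\Gamma$ with $H$ admissible and $p$-solvable. Fix a Hall $p'$-subgroup $G_1=H_1\rtimes\Gamma$ containing $\Gamma$. Put $\tau=\prod_{g\in c}\varpi_g$. This component is full and $G$-invariant.

\begin{lemma}\label{lem:exist}
The set $\cM_h$ is non-empty for every $h$ of order prime to $p$.
\end{lemma}

\begin{proof}
The set $D=\{h\in G_1\mid\cM_h\ne\emptyset\}$ is a subgroup whose conjugates generate $G$. It contains every element of $G_1$ that is conjugate in $G$ to an element of $D$. We show by induction on $|G|$ that, in any $p$-solvable group, these properties force $D=G_1$.

The subgroup $D\cap O_{p'}(G)$ is normal in $G$, and the properties pass to the quotient by it. By Schur--Zassenhaus, they also pass to the quotient by $O_p(G)$. So we may assume that both subgroups are trivial. Then $D$, being normal in $G_1$, centralizes $O_{p'}(G)$. When $O_p(G)=1$, the group $O_{p'}(G)$ contains its centralizer \cite[Chap.~6, Thm.~3.2]{Gor}. Hence $D=1$ and $G=1$.
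\end{proof}

\begin{lemma}\label{lem:inverse}
For each $x\in\cM_1$ there is $y\in\cM_1$ such that $xy$ is a product of pairs. Hence $\Pi=\cM_1[\tau^{-1}]$ is a group.
\end{lemma}

\begin{proof}
If $H=1$, write $x=[g_1]\cdots[g_n]$ and take $y=[g_n^{-1}]\cdots[g_1^{-1}]$. Otherwise let $M\subset H$ be a minimal normal subgroup of $G$. By induction, choose a suitable $y'$ for the image $x'$ of $x$ in $\cM_1(G/M)$.

If $M$ is a $p$-group, lift $y'$ to $y\in\cM_1(G)$. The component $x'y'$ degenerates to the trivial cover with collapsed pairs, for which $\cN=0$. By \S\ref{ss:AS}, all lifts specialize to this cover. So $xy$ is a product of pairs.

If $M$ is a $p'$-group, (F3) gives a lift $y_0\in\cM_\mu(G)$ of $y'$, for some $\mu\in M$. Following the same degeneration, we get $xy_0=w_1\cdots w_l$, where each $w_i$ lies above a pair and has boundary in $M$. The group of $w_i$ is a $p'$-group, so $w_i=[a_i][b_i]$. Put $w_i^*=[b_i^{-1}][a_i^{-1}]$ and take $y=y_0w_l^*\cdots w_1^*$.
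\end{proof}

\begin{proposition}\label{prop:pprime}
Let $M\subset H$ be a normal $p'$-subgroup of $G$. There is an integer $a$ such that $x\tau^a=x'\tau^a$ whenever $x,x'\in\cM_1(G)$ have the same image in $\cM_1(G/M)$ and $\omega(x)=\omega(x')$.
\end{proposition}

\begin{proof}
Replace $G$ by $\widehat G$, and $M$ by its preimage. Now $H_2(G,\Z)_{(p|\Gamma|)'}=0$, and $x,x'$ have the same central boundary.

For a $p'$-subgroup $S$, put $\widetilde S=(\coprod_{h\in S}\cM_h)[\tau^{-1}]$. By the two lemmas, this is a central extension of $S$ by $\Pi$. By \eqref{eq:conj}, $G$ acts trivially on $\Pi$. So the classes of these extensions are compatible with restriction and conjugation. By the stable elements theorem \cite[III.10]{Brown}, the class of $\widetilde G_1$ is the restriction of a class in $H^2(G,\Pi)$ of order prime to $p$.

By the universal coefficient theorem, $H^2(G,\Pi)$ has no $\ell$-torsion for $\ell\nmid p|\Gamma|$. So our class is killed by a power of $|\Gamma|$. Since $|H_1|$ is prime to $|\Gamma|$, it is inflated from $\Gamma$. Hence $\widetilde M\to M$ has a $G_1$-equivariant homomorphic section. The homomorphic sections form a torsor under $\Hom(M,\Pi)$, in which $[G:G_1]$ is invertible. Averaging gives a $G$-equivariant section.

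After clearing denominators, we obtain $R(\mu)\in\cM_\mu$ for $\mu\in M$ such that $R(1)$ is a power of $\tau$ and
\[
R(\mu)R(\mu')=R(\mu\mu')R(1),\qquad{}^gR(\mu)=R(g\mu g^{-1}).
\]

Choose members of $x$ and $x'$ with the same $G/M$-quotient, and lift them to characteristic $0$. Their branch cycles $(g_i)$ and $(g_i')$ have the same product. By Schur--Zassenhaus, $g_i'=\mu_ig_i\mu_i^{-1}$ with $\mu_i\in M$.

Insert into these tuples letters $\langle u\rangle$, for $u\in\cM_\mu$ with $\mu\in M$. Such a letter stands for an additional moving branch point with branch cycle $\mu$, at which we attach a member of $u$ in characteristic $p$. By (F1) and (F3), each resulting word defines a component, which is unchanged by the moves
\[
\langle u\rangle\langle v\rangle=\langle uv\rangle,\qquad
\langle u\rangle g=g\langle{}^{g^{-1}}u\rangle,\qquad
\langle u\rangle g=(\mu g\mu^{-1})\langle u\rangle .
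\]
These merge two moving points, or carry one past a fixed branch point on either side. The $G/M$-cover stays fixed throughout.

Put $\nu_i=(g_1'\cdots g_i')^{-1}g_1\cdots g_i\in M$, so that $\nu_0=\nu_n=1$. Then
\[
\langle R(\nu_{i-1})R(1)\rangle\,g_i
=\langle R(\mu_i)\rangle\langle R(\mu_i^{-1}\nu_{i-1})\rangle\,g_i
=g_i'\,\langle R(\nu_i)R(1)\rangle .
\]
Applying this for $i=1,\dots,n$ gives $xR(1)^2=x'R(1)^2$.
\end{proof}

\subsection{The components of almost every type}\label{ss:class}

Write $x^\Gamma$ for the image of $x$ in $\cM_1(\Gamma)$. Call a type $m$ \emph{good for $G$} if $x\mapsto(x^\Gamma,\omega(x))$ is a bijection
\[
\{\text{full }x\in\cM_1(G)\text{ of type }m\}\longrightarrow\{\text{full }y\in\cM_1(\Gamma)\text{ of type }m\}\times B .
\]

\begin{theorem}\label{thm:comp}
The types that are not good for $G$ form a sparse set. If $H$ has $p$-length at most $1$, then each $\Lambda_\varepsilon$ contains only finitely many of them.
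\end{theorem}

\begin{proof}
Call a set of types \emph{negligible} if it is sparse, or, for the second assertion, if it is finite in each $\Lambda_\varepsilon$. Either notion is preserved by finite unions and by translation by a multiple of $\one$. The types with some coordinate below a fixed bound form a negligible set, so we assume that all $m_\kappa$ are large. By (F2), multiplication by a fixed power of $\varpi$ is then bijective on the full $\Gamma$-components of the types concerned. Their number in each type is bounded, by Lemma~\ref{lem:blocks} and \eqref{eq:conj}.

\emph{Surjectivity.} Lemma~\ref{lem:exist} for $\widehat G$ gives, for each $z\in B$, a component $x_z$ with $\omega(x_z)=z$. Multiply by covers induced from $\Gamma$ and by pairs. By Lemma~\ref{lem:inverse}, we can arrange that every $x_z$ is full and that $x_z^\Gamma=\varpi^l$, for one fixed $l$. Any full $\Gamma$-component of type $m$ is $y_0\varpi^l$. The component $y_0x_z$ lies above it and has invariant $z$.

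\emph{Injectivity.} We induct on $|H|$. Let $M\subset H$ be a minimal normal subgroup of $G$, and put $G'=G/M$. Fix a large $J$. Outside a negligible set, all the types $m-2i\one$ with $0\le i\le J$ are good for $G'$. Let $x,x'$ be full of such a type $m$, with the same invariants. They have the same image $y\in\cM_1(G')$, and $y=y_0\varpi^J$ with $y_0$ full.

Suppose first that $M$ is a $p'$-group. By (F3), $x=uw$, where $w$ lies above $\varpi^J$ and has group contained in $M\rtimes\Gamma$. Apply Lemma~\ref{lem:blocks} to $w$, and use \eqref{eq:conj} to turn blocks into pairs. For any given $l$, if $J$ is large enough, we get $x=x_0\varpi^l$ with $x_0$ full. Likewise $x'=x_0'\varpi^l$. The components $x_0,x_0'$ have the same invariants, so they have the same image in $\cM_1(G')$. Proposition~\ref{prop:pprime} gives $x_0\tau^a=x_0'\tau^a$. Taking $l\ge a|c|$ and using \eqref{eq:conj}, we obtain $x=x'$.

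Suppose now that $M=A$ is a $p$-group, which we may assume is a non-trivial module. Write $y=y_1\varpi^2$ with $y_1$ full. By \eqref{eq:mono} and Proposition~\ref{prop:p}, we have $x=x'$ as soon as $d_A(y)=d_A(y_1)$. It remains to show that the types of the full $G'$-components $z$ with $d_A(z\varpi)<d_A(z)$ form a negligible set.

If $H$ has $p$-length at most $1$, then $G'$ acts on $A$ through a $p'$-quotient $H_0\rtimes\Gamma$. The number $d_A$ is computed on the corresponding quotient cover, so Theorem~\ref{thm:nojump} applies.

In general, consider the part of a line $m+2\Z\one$ that lies in $\Lambda_\varepsilon$. By induction, after deleting boundedly many types, it consists of boundedly many runs of consecutive large types that are good for $G'$. In each run, the full components form boundedly many sequences $z,z\varpi,z\varpi^2,\dots$. Along such a sequence,
\[
d_A=\sum_j\bigl(a_j-\min_ia_i\bigr)+f\min_j\dim\cN_j
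\]
is non-increasing. Its first term is constant, and its second is bounded by Theorem~\ref{thm:prank}. So it decreases boundedly many times.
\end{proof}

\subsection{A bound for every type}\label{ss:bound}

A cover can have exponentially many lifts, so even a few exceptional types could affect the average over all fields.

\begin{proposition}\label{prop:bound}
Suppose that the Sylow $p$-subgroup $P$ of $H$ is normal. Then the number of full components in $\cM_1(H\rtimes\Gamma)$ of a given type is bounded independently of the type.
\end{proposition}

\begin{proof}
Put $G_0=(H/P)\rtimes\Gamma$. By Lemma~\ref{lem:blocks} and \eqref{eq:conj}, the statement holds for $G_0$. Fix a full $x\in\cM_1(G_0)$. By Burnside's lemma, the number of components above $x$ is the mean number of lifts fixed by an element $\sigma$ of the monodromy. The chief factors $A$ of $H\rtimes\Gamma$ inside $P$ are irreducible $G_0$-modules. Lifting through them one at a time, we see that $\sigma$ fixes at most $\prod_A|V_A^\sigma|$ lifts.

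Call a family of representations $V$ \emph{moderate} if, for each $e$, the mean of $|V^\sigma|^e$ is bounded. This mean is the number of orbits on $V^e$. By H\"older's inequality, it suffices to show that each $V_A$ is moderate as $x$ varies.

Moderation may be checked on a subgroup, and on the graded pieces of a stable filtration of bounded length. It also passes to subgroups of bounded index. So suppose that $x$ has a boundary stratum with boundedly many parts, on which $\dim V_A$ drops by a bounded amount. Restricting to the decomposition group of the stratum, we may treat the parts separately and ignore those of bounded degree.

\emph{Step 1: reduction to covers in which each class is frequent or absent.}
The cone of non-negative types is the union of the $f$ rational polyhedral cones on which a given $a_j$ is minimal. Choose generators $w$ of their extremal rays, with coordinates divisible by $|G_0|^2$. For each $w$, let $c_w$ be the union of the classes that occur in $w$, and let $S_w$ be the normal subgroup it generates. Let $y_w$ be the product of blocks of type $w$ in which conjugate elements occur equally often. Its group is $S_w$.

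By Lemma~\ref{lem:blocks} and \eqref{eq:conj},
\[
x=x_0\prod_wy_w^{n_w},
\]
where $x_0$ is full of bounded degree and the $w$ belong to a single cone. The function $\min_ja_j$ is additive on that cone.

By Clifford's theorem, the irreducible $S_w$-constituents of $A_j$ are conjugate under $G_0$. So on $y_w^{n_w}$ they contribute equally to $a_j$. Every irreducible $\F_p[S_w]$-summand of $A$ has constituents in every $A_j$. Apply Theorem~\ref{thm:prank} to these summands, with the group $S_w$. We find that $\dim V_A=f\min_ja_j-O(1)$ on $y_w^{n_w}$. Hence $\dim V_A$ drops by a bounded amount in this degeneration of $x$.

It remains to treat $y=y_w^n$ for large $n$, regarded as a component for $S=S_w$, with an irreducible $\F_p[S]$-module $A'$. We may assume that $A'$ is non-trivial.

\emph{Step 2: producing pairs.}
Fix $e$, and choose $g\in c_w$ acting non-trivially on $A'$. Let $L_0$ be a large constant. If $g^{-1}\in c_w$, write $y=y_1\varpi_g^{L_0}$ with $y_1$ full. Otherwise write $y=y_1\beta_g^{L_0}$ with $y_1$ full. By \eqref{eq:mono} and Theorem~\ref{thm:prank}, there is $L$ with $2e\le L\le L_0$ and
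\begin{equation}\label{eq:flat}
d_{A'}(y_1\varpi_g^{L-2e})=d_{A'}(y_1\varpi_g^L).
\end{equation}

In both cases $y$ has a boundary stratum with main part $y_2=y_1\varpi_g^L$ and other parts of bounded total degree. This is clear in the first case. In the second, use $\beta_g=[g]\cdot[g]^{\ord(g)-1}$, and attach $[g]^{\ord(g)-1}$ at each of the $L$ branch points of $y_2$ in the class of $g^{-1}$. These are its only branch points in that class, so choosing the points of attachment costs a bounded index. By Theorem~\ref{thm:prank}, $\dim V_{A'}$ drops by a bounded amount. So it suffices to bound the number of orbits on $V_{A'}^e$ for $y_2$.

\emph{Step 3: counting the orbits.}
Apply Proposition~\ref{prop:p} to the extensions $(A')^i\rtimes S\to(A')^{i-1}\rtimes S$ in turn. By \eqref{eq:flat} and induction on $i$, exactly one full $(A')^i\rtimes S$-component lies above $y_1\varpi_g^{L-2e+2i'}$ whenever $i\le i'\le e$.

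Thus, for $i\le e$, the monodromy of $y_2$ is transitive on the $i$-tuples in $V_{A'}$ that are linearly independent over $\mathrm{End}_S(A')$ modulo $Z^1(S,A')$. It fixes the bounded subspace $Z^1(S,A')$ pointwise. Hence it has boundedly many orbits on $V_{A'}^e$.
\end{proof}

\section{The function field moments as $q\to\infty$}\label{s:moments}

Let $G=H\rtimes\Gamma$, and let $q$ be a power of $p$ with $\ord(\im\delta)\mid q-1$. Then $\delta$ takes values in $B$. The Hurwitz schemes of connected covers with boundary $1$ are defined over $\F_p$ and are smooth, of dimension $n$ in degree $n$.

The $\F_q$-points of the scheme for $\Gamma$ are the elements of $E_\Gamma(q^n,\F_q(t))$. The $\F_q$-points of the scheme for $G$ above a given $K$ are the surjections $G^\#(K)\rtimes\Gamma\to G$ over $\Gamma$. By Schur--Zassenhaus, $H$ permutes the $[H:H^\Gamma]$ sections of $G\to\Gamma$ transitively, and conjugation does not change $\omega$. So the number of points above $K$ with invariant $\delta$ is
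\begin{equation}\label{eq:count}
[H:H^\Gamma]\cdot\#\{\pi\in\Sur_\Gamma(G^\#(K),H)\mid\omega_\pi=\delta\}.
\end{equation}

For fixed $n$, a geometric component fixed by the Frobenius of $\F_q$ has $q^n+O_n(q^{n-1/2})$ rational points, by the Lang--Weil estimate. The other components have none. Frobenius raises the invariant to the power $q^{\pm1}$, so it fixes $\delta$. Hence, for a type that is good for $G$, the fixed full $G$-components with invariant $\delta$ correspond bijectively to the fixed full $\Gamma$-components.

\subsection{Proof of Theorem~\ref{thm:types}}

Let $\Sigma$ be the set of types that are not good for $G$. It has the stated properties by Theorem~\ref{thm:comp}. Let $m\notin\Sigma$ and $E_\Gamma(m,q)\ne\emptyset$. Then the two sets of fixed components of type $m$ have the same positive size. So the ratio of their numbers of points is $1+O_m(q^{-1/2})$. The theorem follows from \eqref{eq:count}. \qed

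\subsection{Proof of Theorem~\ref{thm:main}}

The values of $q$ prime to $|H|$ are covered by \cite[Thm.~1.1]{Liu}. Only finitely many characteristics remain, so fix one of them, $p$. Since its Sylow $p$-subgroup is normal, $H$ is $p$-solvable of $p$-length at most $1$.

Let $b_\Gamma(q,n)$ be the number of fixed full $\Gamma$-components of degree $n$. Let $b_G^\delta(q,n)$ be the corresponding number for $G$, with invariant $\delta$. Let $d$ be the number of orbits of the $q$-th power map on the classes $\kappa$. By \cite[Lem.~4.4]{Liu} for the trivial $\Gamma$-group, which comes from \cite[\S12]{LWZB}, we have $b_\Gamma(q,n)\gg n^{d-1}$ for large $n$ in a non-empty set of residue classes, and $b_\Gamma(q,n)=0$ outside these classes. The classes and constants depend only on $q$ modulo $|\Gamma|^2$. When $b_\Gamma(q,n)=0$, also $b_G^\delta(q,n)=0$.

The type of a fixed component is constant on the $d$ orbits. For small $\varepsilon$, there are $O(\varepsilon n^{d-1}+n^{d-2})$ such types of degree $n$ outside $\Lambda_\varepsilon$. By Proposition~\ref{prop:bound}, each contributes $O(1)$ to both counts. For large $n$, all types in $\Lambda_\varepsilon$ are good by Theorem~\ref{thm:comp}, and contribute equally to both. Letting $\varepsilon\to0$, we obtain
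\[
b_G^\delta(q,n)=(1+o(1))\,b_\Gamma(q,n)\qquad(n\to\infty),
\]
uniformly in $q$.

Now fix a large $N$ and let $q\to\infty$ in a residue class modulo $|\Gamma|^2$. Both sums in Theorem~\ref{thm:main} are dominated by the largest $n\le N$ with $b_\Gamma(q,n)\ne0$, and this $n$ is $N-O(1)$. By \eqref{eq:count}, their ratio is
\[
\frac1{[H:H^\Gamma]}\cdot\frac{b_G^\delta(q,n)}{b_\Gamma(q,n)}+O_N(q^{-1/2}).
\]
Letting $N\to\infty$ completes the proof. \qed

\end{document}
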